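\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\renewcommand{\k}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\renewcommand{\t}{\mathfrak t}
\renewcommand{\l}{\mathfrak l}
\newcommand{\q}{\mathfrak q}
\newcommand{\z}{\mathfrak z}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\renewcommand{\i}{\mathrm i}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\db}{\bar\partial}

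\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The pluriclosed flow on quotients of real semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the pluriclosed flow, for arbitrary initial data, on compact quotients $\Gamma\backslash G$ of non-compact real semisimple Lie groups with a regular complex structure. After rescaling, every solution collapses to the K\"ahler--Einstein metric of the Hermitian locally symmetric space $\Gamma\backslash G/K$. When $G$ has no compact factors, every solution is smoothly asymptotic to an explicit family of left-invariant metrics.
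\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $g$ be a Hermitian metric on a compact complex manifold $(X,J)$, with fundamental form $\omega=g(J\cdot,\cdot)$. It is called \textit{pluriclosed} when $\partial\db\omega=0$. The \textit{pluriclosed flow} of Streets and Tian \cite{ST} is the equation
$$\partial_t\omega=-\rho_B^{1,1},$$
where $\rho_B$ is the Ricci form of the Bismut connection. On K\"ahler metrics it reduces to $\partial_t\omega=-\operatorname{Ric}(\omega)$. If $X$ is K\"ahler and $c_1(X)=0$, then the K\"ahler--Ricci flow converges to a Ricci-flat metric. Without the K\"ahler assumption there may be nothing to converge to, and Garcia-Fernandez, Jordan and Streets raised the following question.

\begin{problem}[{\cite[\S1]{GJS}}]\label{problem}
Suppose $c_1(X)=0$, but no pluriclosed metric on $X$ has $\rho_B=0$. How does the pluriclosed flow on $X$ degenerate?
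\end{problem}

This article solves the problem for quotients of semisimple Lie groups. Let $G$ be such a group, with Lie algebra $\g$, and let $J$ be a \textit{regular} complex structure: $J$ is invariant under left translations, and under right translations by a Cartan subgroup. For a cocompact lattice $\Gamma$, the manifold $X=\Gamma\backslash G$ has $c_1(X)=0$. Kwong \cite{K1} decided, by means of Vogan diagrams, when $X$ carries a pluriclosed metric. If it does, then for a suitable maximal compact subgroup $K$ the space $G/K$ is Hermitian symmetric, and
$$\pi:X\to Y:=\Gamma\backslash G/K$$
is a holomorphic map onto a compact orbifold (see \S\ref{grading subsection}). Let $g_Y$ be the locally symmetric K\"ahler metric on $Y$ with $\operatorname{Ric}(\omega_Y)=-\omega_Y$.

\begin{maintheorem}\label{main}
Let $G$ be a connected non-compact real semisimple Lie group with finite centre, let $J$ be a regular complex structure on $G$, and let $\Gamma$ be a cocompact lattice. Let $\omega_0$ be any pluriclosed metric on $X=\Gamma\backslash G$. Then the pluriclosed flow $\omega_t$ starting at $\omega_0$ is defined for all $t\geq0$, and
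$$\omega_t/t\longrightarrow\pi^*\omega_Y\qquad\text{uniformly as }t\to\infty.$$
Moreover, $(X,g_t/t)$ converges to $(Y,g_Y)$ in the Gromov--Hausdorff topology.
\end{maintheorem}

No symmetry is required of $\omega_0$. Regularity is automatic for left-invariant complex structures when $\g$ is of inner type \cite[\S3.1]{Snow}. When $G$ has no compact factors, the assumption on the centre is no restriction \cite[Corollary 5.17]{Rag}.

The case of compact $G$ is known, and the behaviour there is different: every solution converges to a Bismut-flat metric. This was shown in \cite{GJS} under a cohomological hypothesis, and by Lauret \cite[Theorem 8.10]{Lau} in general. On K\"ahler manifolds, Streets \cite{S3} recently determined the maximal existence time, and proved convergence of the normalised flow when $c_1<0$. The manifolds of Theorem \ref{main} are never K\"ahler. Fusi, Stanfield and Vezzoni \cite{FSV} proved long-time existence for arbitrary initial data on certain Lie group quotients and on some torus bundles over non-positively curved K\"ahler manifolds; see also \cite{GJS} for surfaces. Limits of solutions with symmetry are studied in \cite{Bol,S2,FLS}. The existence assertion in Theorem \ref{main} is in the spirit of \cite{GJS,FSV}, and falls out of our estimates. The new content is the asymptotic behaviour, which to our knowledge had not been determined for any non-compact semisimple $G$. We do not address Problem \ref{problem} for general $X$.

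\subsection{Refined statements}
Write $\g=\k\oplus\p$ for the Cartan decomposition, and $B_1,\dots,B_s$ for the Killing forms of the simple ideals of $\g$. Averaging $\omega_0$ produces constants $\kappa_1,\dots,\kappa_s>0$ (Proposition \ref{kwong}). Set
$$b:=-\sum_i\kappa_iB_i,\qquad g^\circ_t:=b|_\k\oplus(-b)|_\p+t\,\pi^*g_Y .$$
Each $g^\circ_t$ is a left-invariant Hermitian metric, and $g_0^\circ$ is the pluriclosed metric found in \cite{K1}.

\begin{maintheorem}\label{refined}
In the setting of Theorem \ref{main}, the following hold.
\begin{enumerate}[\normalfont (a)]
\item There is $C>0$ such that $C^{-1}g^\circ_t\leq g_t\leq Cg^\circ_t$ for all $t\geq 0$.
\item The Riemannian curvature of $g_t$ is bounded independently of $t$, and the Bismut curvature of $g_t$ tends to zero uniformly.
\item If $\g$ has no compact ideals, then $\|g_t-g^\circ_t\|_{C^k(X,g^\circ_t)}\to0$ for every $k\geq0$.
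\end{enumerate}
\end{maintheorem}

Thus, in case (c), the flow forgets everything about $\omega_0$ except the numbers $\kappa_i$. The fibres of $\pi$ are quotients of $K$, and usually have positive curvature in some directions. This has the following consequence.

\begin{corollary}\label{type}
If $\g$ is not a sum of copies of $\sl(2,\R)$, then $t\max_X|\mathrm{Rm}(g_t)|\to\infty$ for every initial metric. That is, the collapse in Theorem \ref{main} has unbounded curvature.
\end{corollary}

Table \ref{table} lists the cases of rank two.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c}
$\g$ & $\dim_\C X$ & $G/K$ & Generic fibre of $\pi$\\\hline
$\sl(2,\R)\oplus\sl(2,\R)$ & 3 & bidisc & elliptic curve\\
$\su(2)\oplus\sl(2,\R)$ & 3 & disc & Hopf surface\\
$\su(2,1)$ & 4 & ball in $\C^2$ & Hopf surface\\
$\so(3,2)$ & 5 & Siegel space of genus $2$ & Hopf surface
\end{tabular}
\caption{Collapse on quotients of non-compact groups of rank two.}
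\label{table}
\end{table}

\subsection{Article outline and proof strategy}
In \S\ref{flow section} we recall from \cite{JS,GJS} that the pluriclosed flow is a Hermitian--Yang--Mills flow on a holomorphic bundle $Q$ of rank $2\dim_\C X$. Along such a flow, the squared norm of a holomorphic tensor is a subsolution of the heat equation.

The ideas of \cite{K1} enter in \S\ref{groups section}. Symmetrisation shows that $Q$ is the bundle attached to the \textit{indefinite} bi-invariant form $b$, whatever $\omega_0$ is. Hence $Q$ is a holomorphic bundle of Lie algebras isomorphic to $\g^\C$. Kwong's condition on the Vogan diagram provides an element $E$ which grades $\g^\C$ in degrees $-1,0,1$. Up to sign, $E$ is the vector that \cite{K1} uses, through Stiemke's theorem, to rule out balanced metrics. We regard it as a section of $Q$ which is almost holomorphic for large $t$.

The main estimate is in \S\ref{C0 section}. A Schwarz lemma bounds $g_t$ from below in the directions of $Y$. An upper bound requires control of the second fundamental form of $\pi^*\Omega_Y\subseteq Q$. This subbundle is an eigenbundle of $\ad E$, so the norms of $E$ and of the Lie bracket supply that control. The device of absorbing torsion in the evolution of a volume form by a bounded subsolution comes from Streets \cite{S1}, where the subsolution is the squared norm of a torsion potential.

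In \S\ref{C1 section} we adapt the Calabi-type estimate of \cite{JS}, and show that the metric on $Q$ becomes parallel at scale $\sqrt t$. In \S\ref{limit section} we identify the limit using the holonomy of $G/K$.

\section{The pluriclosed flow as a flow of bundle metrics}\label{flow section}

In this section, $\omega_t$ is a solution of the pluriclosed flow on a compact complex manifold $X$. We write $\Omega_X$ for the holomorphic cotangent bundle and $\omega=\i g_{j\bar k}dz^j\wedge d\bar z^k$. We set
$$\TT_{ij\bar k}:=\partial_ig_{j\bar k}-\partial_jg_{i\bar k},\qquad \Delta:=g^{i\bar j}\partial_i\partial_{\bar j},\qquad \LL:=\partial_t-\Delta.$$
For a holomorphic bundle with Hermitian metric $h$, the Chern curvature is $F_{i\bar j}=[\nabla_i,\nabla_{\bar j}]$, and $S^h:=g^{i\bar j}F_{i\bar j}$. For a section $\sigma$, the symbols $\nabla\sigma$ and $\bar\nabla\sigma$ denote the $(1,0)$ and $(0,1)$ parts of its covariant derivative. In a unitary frame, the flow reads
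\begin{equation}\label{flow}
\partial_tg_{k\bar l}=-S^g_{k\bar l}+\sum_{i,p}\TT_{ki\bar p}\overline{\TT_{li\bar p}}.
\end{equation}

\subsection{Generalised metrics}
Let $\omega'$ be a real $(1,1)$-form with $\partial\db\omega'=0$, not necessarily positive. Let $Q_{\omega'}$ be the bundle $T^{1,0}X\oplus\Omega_X$ with the holomorphic structure
$$\db_{\bar W}(V+\xi):=\db_{\bar W}V+\db_{\bar W}\xi-\i\,\partial\omega'(V,\cdot,\bar W).$$
The subbundle $\Omega_X$ and the symmetric pairing $(V+\xi,V'+\xi')\mapsto\xi(V')+\xi'(V)$ are holomorphic. We call a Hermitian metric on $Q_{\omega'}$ \textit{compatible} if the pairing gives an isometry $Q_{\omega'}\to Q_{\omega'}^*$.

\begin{proposition}[\cite{Bis,JS,GJS}]\label{HYM}
Suppose $\partial\omega_0-\partial\omega'$ is $\db$-exact. Then $Q_{\omega'}$ carries a smooth family of compatible Hermitian metrics $H=H_t$ such that
\begin{enumerate}[\normalfont (i)]
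\item the restriction of $H_t$ to $\Omega_X$ is the dual of $g_t$,
\item $H^{-1}\partial_tH=-S^H$, and
\item the norms of the Chern curvature of $H_t$ and of the Bismut curvature of $g_t$ agree up to a universal factor.
\end{enumerate}
\end{proposition}

For $\omega'=\omega_0$, the metric $H_t$ is the pull-back of $g_t\oplus g_t^{-1}$ by a shear $V+\xi\mapsto V+\xi+\beta_t(V,\cdot)$, where $\beta_t$ is a $(2,0)$-form. Part (ii) is \cite[Proposition 3.2]{JS}, in the global form given in \cite{GJS}, and (iii) is Bismut's identity (see \cite[\S\S2--3]{GJS}). The general case follows, because a $\db$-primitive of $\partial\omega_0-\partial\omega'$ gives a shear which identifies $Q_{\omega'}$ holomorphically with $Q_{\omega_0}$. From now on $Q:=Q_{\omega'}$, and norms are taken with respect to $g_t$ and $H_t$ unless stated otherwise.

\subsection{Two evolution equations}
Put $\Box:=g^{i\bar j}\nabla_i\nabla_{\bar j}$.

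\begin{lemma}\label{bochner}
Let $h_t$ be Hermitian metrics on a holomorphic bundle, and let $\NN:=h^{-1}\partial_th+S^h$. Any smooth family of sections $\sigma$ satisfies
$$\LL|\sigma|^2=-|\nabla\sigma|^2-|\bar\nabla\sigma|^2+2\Re\langle(\partial_t-\Box)\sigma,\sigma\rangle+\langle\NN\sigma,\sigma\rangle.$$
\end{lemma}
\begin{proof}
Since $g^{i\bar j}\nabla_{\bar j}\nabla_i=\Box-S^h$, we have
$$\Delta|\sigma|^2=|\nabla\sigma|^2+|\bar\nabla\sigma|^2+2\Re\langle\Box\sigma,\sigma\rangle-\langle S^h\sigma,\sigma\rangle.$$
Subtract this from $\partial_t|\sigma|^2$.
\end{proof}

The endomorphism $\NN$ is additive under tensor products, and it vanishes on all tensor bundles of $Q$ by Proposition \ref{HYM} (ii).

The next lemma is the computation of \cite[Proposition 3.3]{JS}. We repeat it because our reference connection will not be a Chern connection. Let $D$ denote the $(1,0)$-derivative on $\End Q$-valued tensors defined by the Chern connections of $g$ and $H$.

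\begin{lemma}\label{calabi lemma}
Let $\hat\nabla$ be a fixed connection on $Q$ with $(0,1)$-part $\db$, whose curvature $\hat F$ has type $(1,1)$. Let $\Upsilon:=\nabla-\hat\nabla$, a section of $\Omega_X\otimes\End Q$. Then, for a dimensional constant $C$,
$$\LL|\Upsilon|^2\leq C|\Upsilon|\big(|D\hat F|+|\Upsilon||\hat F|\big).$$
\end{lemma}
\begin{proof}
We have $\partial_t\Upsilon_k=-\nabla_kS^H$ and $\nabla_{\bar j}\Upsilon_k=\hat F_{k\bar j}-F_{k\bar j}$. The Bianchi identities of $\nabla$ and $\hat\nabla$ give
\begin{align*}
D_iF_{k\bar j}+\TT_{ik}^pF_{p\bar j}&=D_kF_{i\bar j},\\
D_i\hat F_{k\bar j}+\TT_{ik}^p\hat F_{p\bar j}&=D_k\hat F_{i\bar j}+[\Upsilon_i,\hat F_{k\bar j}]-[\Upsilon_k,\hat F_{i\bar j}].
\end{align*}
Subtracting and contracting with $g^{i\bar j}$, we obtain
$$(\partial_t-\Box)\Upsilon_k=g^{i\bar j}\TT_{ik}^p\nabla_{\bar j}\Upsilon_p-g^{i\bar j}\big(D_k\hat F_{i\bar j}+[\Upsilon_i,\hat F_{k\bar j}]-[\Upsilon_k,\hat F_{i\bar j}]\big).$$
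In a unitary frame, set $U_{ip}:=\sum_k\overline{\TT_{ik\bar p}}\,\Upsilon_k$. By \eqref{flow}, $\langle\NN\Upsilon,\Upsilon\rangle=-|U|^2$. The first term on the right contributes $2\Re\sum_{i,p}\langle\nabla_{\bar i}\Upsilon_p,U_{ip}\rangle$ to the formula of Lemma \ref{bochner}. This is at most $|\bar\nabla\Upsilon|^2+|U|^2$, so only the terms containing $\hat F$ remain.
\end{proof}

\section{Pluriclosed quotients of semisimple Lie groups}\label{groups section}

For the rest of the article, $G$, $J$, $\Gamma$ and $\omega_0$ are as in Theorem \ref{main}. Let $\q\subseteq\g^\C$ be the $\i$-eigenspace of $J$, and let $\nu$ be the probability measure on $X$ induced by Haar measure.

\subsection{The grading defined by the Vogan diagram}\label{grading subsection}
Averaging $\omega_0$ over $X$, and then over a compact torus, yields a left-invariant pluriclosed metric. Kwong's analysis of such metrics gives the following.

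\begin{proposition}[{\cite[\S\S2, 3.4 and 6]{K1}}]\label{kwong}
There are a maximal compact subgroup $K$, a maximal torus $T\subseteq K$ whose Lie algebra $\t$ is a Cartan subalgebra of $\g$, and a set of positive roots $\Phi^+$ with the following properties.
\begin{enumerate}[\normalfont (i)]
\item $\q=\l\oplus\bigoplus_{\alpha\in\Phi^+}\g^\C_\alpha$, where $\l\oplus\bar\l=\t^\C$.
\item Each connected component of the Vogan diagram of $\Phi^+$ has at most one painted vertex, and a painted vertex has coefficient $1$ in the highest root.
\item There are $\kappa_i>0$ such that $b=-\sum\kappa_iB_i$ satisfies $\int_Xg_0(\xi,\xi')\,d\nu=b(\xi,\xi')$ for all left-invariant fields $\xi,\xi'\in\t$.
\end{enumerate}
\end{proposition}

By (i) and (iii), $\q$ is isotropic for $b$. Define $E\in\i\t$ by requiring $\alpha(E)=1$ for painted simple roots and $\alpha(E)=0$ for the other simple roots. By (ii), $\alpha(E)=0$ for all compact roots and $\alpha(E)=1$ for all positive non-compact roots. Therefore
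$$\g^\C=\p^+\oplus\k^\C\oplus\p^-,\qquad \p^+\subseteq\q,\qquad\p^-\subseteq\bar\q,$$
where $\ad E$ acts on the three summands by $1,0,-1$. In particular, $\p^\pm$ are abelian and $K$-invariant. Hence $\p^+$ defines the complex structure of a Hermitian symmetric space $G/K$, and $G\to G/K$ is holomorphic. Let $m:=\dim\p^+\geq1$, let $\g_c$ be the sum of the compact ideals of $\g$, and let $\k_n:=[\p,\p]$. Then
\begin{equation}\label{k splitting}
\k=\k_n\oplus\g_c,\qquad \k_n^\C=[\p^+,\p^-],\qquad \i E\in\k_n.
\end{equation}

By Selberg's lemma, $\Gamma$ has a normal subgroup of finite index whose image under $\Ad$ is torsion-free. \textit{We replace $\Gamma$ by this subgroup until the proofs of the main theorems in \S\ref{limit section}.} Then $Y$ and $N:=\Gamma\backslash G/T$ are manifolds, and $\pi$ is a fibre bundle with connected fibres. Also, $X\to N$ is a holomorphic principal bundle for a compact complex torus $A$, which is a finite quotient of $(T,J)$.

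The manifold $N$ is K\"ahler. Indeed, choose $\xi\in\i\t$ on which all positive roots are positive. For large $a$, the element $\xi-aE$ is positive on the positive compact roots and negative on the positive non-compact roots. The closed invariant $(1,1)$-form on $G/T$ that it defines is therefore definite.

\subsection{Symmetrising the torsion class}
Let $\omega_b:=b(J\cdot,\cdot)$, an indefinite left-invariant $(1,1)$-form. Expanding $d\omega_b$ and using the invariance of $b$, we get
\begin{equation}\label{cartan}
-\i\,\partial\omega_b(V,V',\bar W)=b([V,V'],\bar W)\qquad\text{for }V,V',W\in\q.
\end{equation}
So $\i(\db-\partial)\omega_b$ is the Cartan $3$-form of $b$, which is closed. Hence $\partial\db\omega_b=0$.

Let $Z_1,\dots,Z_r$ be a basis of $\l$, let $h_{a\bar c}:=b(Z_a,\bar Z_c)$, and let $\theta^a$ be the $Z_a$-components of the Maurer--Cartan form. The $\theta^a$ are $(1,0)$-forms, and the $d\theta^a$ are $(1,1)$-forms pulled back from $N$. We have $\omega_b=\i h_{a\bar c}\theta^a\wedge\bar\theta^c+\chi$, with $\chi$ pulled back from $N$. Given holomorphic $1$-forms $\gamma^a$ on $N$, which are necessarily closed, set
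$$\omega_b^\gamma:=\i h_{a\bar c}(\theta^a+\gamma^a)\wedge(\bar\theta^c+\bar\gamma^c)+\chi.$$
This form is again $\partial\db$-closed, since $\theta^a+\gamma^a$ has the same differential as $\theta^a$.

\begin{proposition}\label{class}
For a suitable choice of $\gamma$, the form $\partial\omega_0-\partial\omega_b^\gamma$ is $\db$-exact.
\end{proposition}
\begin{proof}
For $Z\in\l$, the Lie derivative along $\bar Z$ is $\db\iota_{\bar Z}+\iota_{\bar Z}\db$. So the representation of $A$ on $H^{2,1}_{\db}(X)$ is holomorphic, and hence trivial. We may therefore replace $\omega_0$ by its average $\omega_1$ over $A$.

On $A$-invariant forms, contraction with $Z_a$ or $\bar Z_a$ anticommutes with $\partial$ and $\db$. Thus $\omega_1(Z_a,\bar Z_c)$ is pluriharmonic, hence constant, and it equals $\i h_{a\bar c}$ by Proposition \ref{kwong} (iii). Define $(1,0)$-forms $\theta_1^a$ by $\iota_{\bar Z_c}\omega_1=-\i h_{a\bar c}\theta_1^a$. Then $\partial\db\theta_1^a=0$. Moreover, the forms $\eta^a:=\theta^a_1-\theta^a$ and $\omega_1-\i h_{a\bar c}\theta_1^a\wedge\bar\theta_1^c$ are pulled back from $N$.

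Since $\partial\db\eta^a=0$, the form $\partial\eta^a$ is holomorphic and $\partial$-exact on the K\"ahler manifold $N$, so it vanishes. By Hodge theory, $\eta^a=\gamma^a+\partial f^a$, with $\gamma^a$ holomorphic and $f^a$ a complex function on $N$. Put $\alpha:=-\i h_{a\bar c}\bar f^c(\theta^a+\gamma^a)$. Then
$$\omega_1=\omega_b^\gamma+\db\alpha+\partial\bar\alpha+\chi_1,$$
where $\chi_1$ is a $(1,1)$-form on $N$ with $\partial\db\chi_1=0$. By the $\partial\db$-lemma on $N$, the form $\partial\chi_1$ is $\db$-exact. So is $\partial\db\alpha=-\db\partial\alpha$, and the claim follows.
\end{proof}

The twist by $\gamma$ is locally trivial. On the universal cover $\widetilde G$ of $X$, write $\sum\gamma^aZ_a=df$ with $f$ holomorphic and $\l$-valued. The map
$$\Xi(x):=x\exp\big(f(x)+\bar f(x)\big)$$
is a biholomorphism of $\widetilde G$. It commutes with the right action of $\exp\t$, covers the identity of $G/T$, and satisfies $\Xi^*\omega_b=\omega_b^\gamma$.

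Let $\vartheta=\vartheta_++\vartheta_\k+\vartheta_-$ be the pull-back by $\Xi$ of the Maurer--Cartan form, split according to the grading. A deck transformation changes $\vartheta$ by a constant element of $\Ad(T)$. So we may compute on $X$ exactly as on $G$, using frames on which $\vartheta$ is constant, provided that all objects are $\Ad(T)$-invariant. We call these \textit{invariant frames}. Note that $\vartheta_+$ has type $(1,0)$ and $\vartheta_-$ has type $(0,1)$.

\subsection{The bundle $Q$ as a bundle of Lie algebras}
From now on, we apply Proposition \ref{HYM} with $\omega'=\omega_b^\gamma$.

\begin{lemma}\label{identification}
In invariant frames, the map $V+\bar U\mapsto V+b(\bar U,\cdot)$, for $V,U\in\q$, identifies $\g^\C$ with the fibres of $Q$. The pairing becomes $b$, the holomorphic structure becomes $d^{0,1}+\ad\vartheta^{0,1}$, and the subbundles $\pi^*\Omega_Y\subseteq\Omega_X$ become $\p^-\subseteq\bar\q$.
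\end{lemma}
\begin{proof}
Only the holomorphic structure needs checking. Let $V,V',U,W\in\q$. In $T^{1,0}X$ we have $\db_{\bar W}V=[\bar W,V]^{1,0}$. By duality, $\db_{\bar W}b(\bar U,\cdot)=b([\bar W,\bar U],\cdot)$ in $\Omega_X$. By \eqref{cartan}, the twisting term evaluated on $V'$ is $b([V,V'],\bar W)=b([\bar W,V]^{0,1},V')$. These three terms add up to $\ad\bar W$.
\end{proof}

We shall use four tensors.
\begin{enumerate}[(i)]
\item The Lie bracket $\mu\in\Lambda^2Q^*\otimes Q$. It is holomorphic by the Jacobi identity.
\item The holomorphic inclusion $\iota:\pi^*\Omega_Y\to Q$. Its source carries the metric dual to $g_Y$.
\item The holomorphic inclusion $\iota_c:\g_c^\C\to Q$. Its source carries the metric $b(\cdot,\bar\cdot)$, which is flat.
\item The section $E$. It satisfies $\db E=[\vartheta^{0,1},E]=\vartheta_-$. Here $\vartheta_-$ is the image under $\iota$ of the pull-back of a parallel $\Omega_Y$-valued $(0,1)$-form on $Y$.
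\end{enumerate}

We also need two connections on $Q$, namely
$$\nabla^K:=d+\ad\vartheta_\k,\qquad\hat\nabla:=\nabla^K+\ad\vartheta_-.$$
They have the same $(1,0)$-part, and the $(0,1)$-part of $\hat\nabla$ is $\db$. Both preserve $b$ and $\mu$. Both restrict to the pulled-back Levi-Civita connection on $\p^-$, and to the flat unitary connection on $\g_c^\C$. By the Maurer--Cartan equation, both have curvature
\begin{equation}\label{Fhat}
\hat F(V,\bar W)=-\ad[\vartheta_+(V),\vartheta_-(\bar W)],
\end{equation}
which is of type $(1,1)$. The difference $\Upsilon=\nabla-\hat\nabla$ is skew with respect to $b$, because $H$ is compatible. It satisfies
\begin{equation}\label{derivatives}
\nabla\mu=\Upsilon\cdot\mu,\qquad\nabla E=\Upsilon E,\qquad\nabla\iota=\Upsilon\circ\iota,\qquad\nabla\iota_c=\Upsilon\circ\iota_c.
\end{equation}

Finally, let $|s|_1^2:=b(s_\k,\bar s_\k)-b(s_\p,\bar s_\p)$. For $\tau>0$, define
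$$\hat H_\tau(s,s):=\tau|s_+|_1^2+|s_\k|_1^2+\tau^{-1}|s_-|_1^2,\qquad\hat g_\tau:=b|_\k\oplus\tau(-b)|_\p$$
in invariant frames. The metric $\hat H_\tau$ is compatible, and its restriction to $\Omega_X$ is dual to $\hat g_\tau$. It is the pull-back of $\hat H_1$ by the automorphism $\tau^{\ad E/2}$ of $\g^\C$.

\section{Uniform equivalence}\label{C0 section}

Let $[0,t_{\max})$ be the maximal interval of existence. The letters $C$ and $c$ denote positive constants which may depend on $X$ and $\omega_0$, but not on $t\in[0,t_{\max})$.

\subsection{The Schwarz lemma}
Let $v$ be the matrix of $H|_{\pi^*\Omega_Y}$ in a $g_Y$-unitary frame, and let
$$y:=\tr v=|\iota|^2=\tr_{\omega_t}\pi^*\omega_Y.$$
For Hermitian matrices $v,v'$, set $\RR(v,v'):=-R^Y_{i\bar jk\bar l}v^{i\bar j}v'^{k\bar l}$, where $R^Y$ is the curvature of $g_Y$. The metric $g_Y$ is half the Killing form $B$ on $\p$. So, for a unitary basis $e_i$ of $\p^+$,
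$$\RR(v,v')=\tfrac12B\big(v^{i\bar j}[e_i,\bar e_j],\,v'^{k\bar l}[e_k,\bar e_l]\big).$$
Both arguments lie in $\i\k$, where $B$ is positive. Thus $\RR$ is positive semi-definite. The Einstein condition says that $\RR(1,v)=\tr v$, so the Cauchy--Schwarz inequality gives $\RR(v,v)\geq y^2/m$.

\begin{lemma}\label{schwarz}
We have $\LL y=-|\nabla\iota|^2-\RR(v,v)$. Consequently $y\leq m/\tau$, where $\tau:=t+t_0$ and $t_0:=m/\max_Xy(\cdot,0)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{bochner} to the holomorphic section $\iota$ of $\pi^*T^{1,0}Y\otimes Q$. Only the first factor contributes to $\NN$, and it gives $-\RR(v,v)$. Hence $\LL y\leq-y^2/m$, and the maximum principle applies.
\end{proof}

We keep the notation $\tau=t+t_0$, and put $u:=\tau v$.

\subsection{The Lie bracket and the grading element}

\begin{lemma}\label{theta lemma}
The norms $|\mu|$, $|\iota_c|$ and $|E|$ are bounded. For a suitable constant $C_0$, the function
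$$\Theta:=|\mu|^2+|\iota_c|^2+|E|^2+\tau^{1/2}y+C_0\tau^{-1/2}$$
satisfies $\LL\Theta\leq-|\nabla\mu|^2-|\nabla\iota_c|^2-|\nabla E|^2$.
\end{lemma}
\begin{proof}
Lemma \ref{bochner} gives $\LL|\mu|^2=-|\nabla\mu|^2$ and $\LL|\iota_c|^2=-|\nabla\iota_c|^2$, so these two norms are bounded.

Write $\db E=\iota(\eta)$, where $\eta$ is the pull-back of a parallel form. Then $\Box E=g^{i\bar j}(\nabla_i\iota)(\eta_{\bar j})$ and $|\eta|^2\leq Cy$. By Lemma \ref{schwarz}, $|\Box E|\leq C\tau^{-1/2}|\nabla\iota|$. Therefore
\begin{align}
\LL|E|^2&\leq-|\nabla E|^2-|\bar\nabla E|^2+C\tau^{-1/2}|E||\nabla\iota|,\label{E eq}\\
\LL(\tau^{1/2}y)&\leq-\tau^{1/2}|\nabla\iota|^2+C\tau^{-3/2}.\label{y eq}
\end{align}
Let $e:=(1+|E|^2)^{1/2}$. We have $|\partial|E|^2|^2\leq2|E|^2(|\nabla E|^2+|\bar\nabla E|^2)$, so
$$\LL e=\frac{\LL|E|^2}{2e}+\frac{|\partial|E|^2|^2}{4e^3}\leq C\tau^{-1/2}|\nabla\iota|.$$
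Adding \eqref{y eq} and completing the square, we find $\LL(e+\tau^{1/2}y)\leq C\tau^{-3/2}$. The right side is integrable in $t$, so $|E|$ is bounded. Now the sum of \eqref{E eq} and \eqref{y eq} is at most $-|\nabla E|^2+C\tau^{-3/2}$. The last term of $\Theta$ absorbs this error.
\end{proof}

\subsection{The volume of the base directions}
Let $\II$ be the second fundamental form of $\pi^*\Omega_Y\subseteq Q$. That is, $\II(s)$ is the component of $\nabla s$ orthogonal to $\pi^*\Omega_Y$. Define
$$\varphi:=\tr u-\log\det u.$$
Then $\varphi\geq m$, with equality only if $u=1$, and the sublevel sets of $\varphi$ are compact sets of positive definite matrices.

\begin{lemma}\label{phi lemma}
We have $\LL\varphi=|\II|^2-\tau|\nabla\iota|^2-\tau^{-1}\RR(u-1,u-1)$.
\end{lemma}
\begin{proof}
Let $z^1,\dots,z^m$ be local coordinates on $Y$, and view $\sigma:=\pi^*(dz^1\wedge\dots\wedge dz^m)$ as a holomorphic section of $\Lambda^mQ$. By Lemma \ref{bochner},
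$$\LL\log|\sigma|^2=-\frac{|\nabla\sigma|^2}{|\sigma|^2}+\frac{|\langle\nabla\sigma,\sigma\rangle|^2}{|\sigma|^4}=-|\II|^2.$$
We have $\det v=|\sigma|^2\det g_Y$, and $\Delta\log\det g_Y=y$ by the Einstein condition. Hence
$$\LL(-\log\det u)=|\II|^2+\tau^{-1}(\tr u-m).$$
By Lemma \ref{schwarz}, $\LL\tr u=-\tau|\nabla\iota|^2+\tau^{-1}(\tr u-\RR(u,u))$. Add the two equations, and use $\RR(u-1,u-1)=\RR(u,u)-2\tr u+m$.
\end{proof}

\begin{proposition}\label{C0}
We have $C^{-1}\hat H_\tau\leq H\leq C\hat H_\tau$, and hence $C^{-1}\hat g_\tau\leq g_t\leq C\hat g_\tau$. For a large constant $L$, the function $\Psi:=\varphi+L\Theta$ is bounded and satisfies
\begin{equation}\label{Psi eq}
\LL\Psi\leq-c|\Upsilon|^2.
\end{equation}
\end{proposition}
\begin{proof}
The projection of $Q$ onto $\p^-$ along $\p^+\oplus\k^\C$ is $P=\frac12\ad E\,(\ad E-1)$. It is a polynomial in $\mu$ and $E$, so Lemma \ref{theta lemma} gives
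$$|P|\leq C,\qquad|\nabla P|\leq C(|\nabla\mu|+|\nabla E|).$$
For a section $s$ of $\p^-$, we have $\nabla s=(\nabla P)s+P\nabla s$. Hence $|\II|\leq|\nabla P|$. Note that no lower bound on $u$ has been used. By Lemmas \ref{theta lemma} and \ref{phi lemma}, for large $L$,
\begin{equation}\label{Psi pre}
\LL\Psi\leq-|\nabla\mu|^2-|\nabla E|^2-|\nabla\iota_c|^2-\tau|\nabla\iota|^2.
\end{equation}
Thus $\Psi$ is bounded above. Since $\Theta\geq0$, so is $\varphi$, and therefore $C^{-1}\leq u\leq C$. In other words, $H$ and $\hat H_\tau$ are uniformly equivalent on $\p^-$.

We now bound $H$ from above on the other summands. Let $s\in\p^+$. For any $s'\in Q$,
$$|b(s,s')|=|b(s,Ps')|\leq|s|_1|Ps'|_1\leq C\tau^{1/2}|s|_1|s'|.$$
As $H$ is compatible, this means $|s|\leq C\tau^{1/2}|s|_1$. It follows that $|[s,s']|\leq C|s|_1|s'|_1$ for $s\in\p^+$ and $s'\in\p^-$, because $|\mu|$ is bounded. By \eqref{k splitting}, $H$ is bounded on $\k_n^\C$. It is bounded on $\g_c^\C$ because $|\iota_c|$ is. So $H\leq C\hat H_\tau$. Both metrics are compatible, so passing to duals gives the opposite inequality.

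It remains to deduce \eqref{Psi eq} from \eqref{Psi pre}. Let $\delta$ be a $b$-skew endomorphism of $\g^\C$ which annihilates $\mu$, $E$, $\g_c^\C$ and $\p^-$. Then $\delta$ is a derivation commuting with $\ad E$, so it preserves $\p^+$. Being skew, it vanishes on $\p^+$. Hence it vanishes on $[\p^+,\p^-]$, and $\delta=0$. By linear algebra, every $b$-skew endomorphism $\delta$ therefore satisfies
$$|\delta|^2\leq C\big(|\delta\cdot\mu|^2+|\delta E|^2+|\delta|_{\g_c^\C}|^2+|\delta|_{\p^-}|^2\big)$$
in the norm $\hat H_1$. Conjugating by $\tau^{\ad E/2}$, the same inequality holds for $\hat H_\tau$, and hence for $H$. Now apply it to the components of $\Upsilon$ and use \eqref{derivatives}, noting that $|\Upsilon|_{\p^-}|^2\leq C\tau|\nabla\iota|^2$.
\end{proof}

\section{Derivative estimates}\label{C1 section}

\subsection{The scale-invariant bound}

\begin{proposition}\label{C1}
Let $W:=\tau|\Upsilon|^2$. For a large constant $L'$,
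\begin{equation}\label{W eq}
\LL(W+L'\Psi)\leq-W/\tau.
\end{equation}
In particular, $W\leq C$.
\end{proposition}
\begin{proof}
By \eqref{Fhat}, $\hat F=(\iota\otimes\bar\iota)F^Y$, where $F^Y$ is a $\nabla^K$-parallel section of $\pi^*(\Omega_Y\otimes\bar\Omega_Y)\otimes\End Q$. It takes values in $\ad\k^\C$, so it is bounded with respect to $g_Y$ and $H$. Thus $|\hat F|\leq Cy$.

Next we differentiate. The factor $\bar\iota$ is antiholomorphic, so it has no $(1,0)$-derivative, and $DF^Y=[\Upsilon,F^Y]$. The Chern connection of $\Omega_X\subseteq Q$ is the orthogonal projection of $\nabla$, so $|D\iota|\leq|\nabla\iota|\leq|\Upsilon|y^{1/2}$. Altogether, $|D\hat F|\leq C|\Upsilon|y$.

Lemma \ref{calabi lemma} now gives $\LL|\Upsilon|^2\leq C|\Upsilon|^2/\tau$, so $\LL W\leq C|\Upsilon|^2$. Combining this with \eqref{Psi eq} proves \eqref{W eq}. The bound on $W$ follows from the maximum principle.
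\end{proof}

\begin{corollary}\label{regularity}
We have $t_{\max}=\infty$. In invariant frames of $TX$ and $Q$ that are orthonormal for $\hat g_\tau$ and $\hat H_\tau$, the matrix of $H_t$ and all its iterated derivatives along the frame are bounded independently of $t$.
\end{corollary}
\begin{proof}
Fix a small $\delta>0$, let $t_1\in[\delta,t_{\max})$, and take such frames at time $t_1$. The structure constants of the frame of $TX$ are bounded independently of $t_1$, and so are the coefficients of $\ad\vartheta^{0,1}$. We pull back by the exponential map of $\widetilde G$ to a ball of fixed radius. There the frame fields are uniformly independent and have uniformly bounded derivatives of all orders.

On this ball, and for $t\in[t_1-\delta,t_1]$, the equation $H^{-1}\partial_tH=-S^H$ takes the form
$$\partial_tH=a^{ij}(x,H)\,\partial_i\partial_jH+f(x,H,\partial H).$$
The principal part is scalar, and $a$ and $f$ are smooth, uniformly in $t_1$. By Propositions \ref{C0} and \ref{C1}, the matrices $H$, $H^{-1}$ and $\partial H$ are bounded, and $a$ is uniformly elliptic. So each entry of $H$ solves a uniformly parabolic scalar equation with bounded right side. The interior Krylov--Safonov, $W^{2,1}_p$ and Schauder estimates \cite{Lie}, applied in turn, bound all derivatives of $H$ at time $t_1$.

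The dual of $g_t$ is a restriction of $H_t$. So if $t_{\max}$ were finite, then $g_t$ would extend smoothly to $t_{\max}$ as a metric. This contradicts short-time existence \cite{ST}.
\end{proof}

\subsection{Decay}
Let $H^\sharp$ be the pull-back of $H$ by $\tau^{-\ad E/2}$. It is compatible and uniformly equivalent to $\hat H_1$, and its restriction to $\pi^*\Omega_Y$ is $u$. We have $\nabla-\nabla^K=\Upsilon+\ad\vartheta_-$, and $|\ad\vartheta_-|\leq C/\tau$. Since $\nabla$ preserves $H$ and $\nabla^K$ preserves $\ad E$,
\begin{equation}\label{sharp}
|\nabla^KH^\sharp|_{\hat g_\tau,\hat H_1}\leq C(|\Upsilon|+\tau^{-1}).
\end{equation}

\begin{lemma}\label{oscillation}
The function $\Psi$ converges uniformly to a constant as $t\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{Psi eq}, $M(t):=\max_X\Psi(\cdot,t)$ is non-increasing, so it converges. We show that the oscillation of $\Psi$ tends to zero, using a standard barrier pulled back from $G/K$.

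The function $\Psi$ is built from $H^\sharp$ and from $\nabla^K$-parallel tensors. So \eqref{sharp} and Proposition \ref{C1} give $|d\Psi|_{\hat g_\tau}\leq C\tau^{-1/2}$. The fibres of $\pi$ are connected and have bounded diameter for $\hat g_\tau$. Hence
\begin{equation}\label{lipschitz}
|\Psi(x,t)-\Psi(x',t)|\leq C\,d_Y(\pi x,\pi x')+C\tau^{-1/2}.
\end{equation}

Fix $\varepsilon>0$, and suppose that $\Psi(x_1,t_1)\leq M(t_1)-2\varepsilon$ for some large $t_1$. For $t\geq t_1$, the function $f:=M(t_1)-\Psi$ satisfies $f\geq0$ and $\LL f\geq0$. By \eqref{lipschitz}, there is $r\in(0,1]$, depending only on $\varepsilon$, such that $f(\cdot,t_1)\geq\varepsilon$ over the ball of radius $r$ about $\pi x_1$.

We pass to the covering $X\times_Y(G/K)$ of $X$, which maps properly to $G/K$. Let $d$ be the distance in $G/K$ from a lift of $\pi x_1$; its square is smooth. Let $\tau_1:=t_1+t_0$, let $s:=\log(\tau/\tau_1)\in[0,1]$, and define
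$$\zeta:=r^2+(1+\operatorname{diam}Y)^2s-d^2,\qquad w:=e^{-as}\max(\zeta,0)^3.$$
Since $\pi$ is holomorphic, $\tau\LL$ acts on such pulled-back functions as $\partial_s-u^{i\bar j}\partial_i\partial_{\bar j}$, where $C^{-1}\leq u\leq C$. Where $\zeta>0$, we have $|\tau\LL\zeta|\leq C$ and $u^{i\bar j}\zeta_i\zeta_{\bar j}\geq cd^2\geq c(r^2-\zeta)$. Therefore
$$\tau\LL w\leq e^{-as}\zeta\,(-a\zeta^2+C\zeta-cr^2)\leq0,$$
provided that $a=a(r)$ is large.

At $s=0$ we have $\varepsilon w\leq f$, and $w$ has compact support. By the maximum principle, $\varepsilon w\leq f$ at $s=1$ as well. At that time $w\geq e^{-a}$ on the set $\{d\leq\operatorname{diam}Y\}$, which surjects onto $X$. So $M$ drops by at least $\varepsilon e^{-a}$ after time $t_1$. Since $M$ converges, this is impossible for large $t_1$.
\end{proof}

\begin{proposition}\label{decay}
The function $W=\tau|\Upsilon|^2$ tends to zero uniformly as $t\to\infty$.
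\end{proposition}
\begin{proof}
Let $M_\infty$ be the limit of $\Psi$, and fix $\varepsilon>0$. For large $t$ we have $|\Psi-M_\infty|\leq\varepsilon$. Then $V:=W+L'(\Psi-M_\infty-\varepsilon)$ satisfies $V\leq W$, so \eqref{W eq} gives $\LL(\tau V)\leq0$. Hence $V\leq C_\varepsilon/\tau$, and $\limsup\max_XW\leq2L'\varepsilon$.
\end{proof}

\section{The limit}\label{limit section}

By \eqref{sharp} and Proposition \ref{decay}, $\nabla^KH^\sharp\to0$ uniformly with respect to the \textit{fixed} metrics $\hat g_1$ and $\hat H_1$. By the Arzel\`a--Ascoli theorem, every sequence of times tending to infinity has a subsequence along which $H^\sharp$ converges uniformly. We call any such limit $H_\infty$ a \textit{limit metric}. It is compatible and $\nabla^K$-parallel. So it is invariant under the curvature \eqref{Fhat}, and hence under $\ad\k_n$.

\begin{lemma}\label{u limit}
The subbundles $\p^+$, $\k^\C$ and $\p^-$ are orthogonal for every limit metric. Moreover, $u\to1$ uniformly.
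\end{lemma}
\begin{proof}
The first claim holds because $\i E\in\k_n$.

Write $\p^-=\bigoplus_j\p_j^-$ according to the non-compact simple ideals of $\g$. The summands are irreducible and pairwise inequivalent under $\k_n$. By Schur's lemma, every subsequential limit $u_\infty$ of $u$ acts on each $\p_j^-$ as a scalar $c_j$. Each de Rham factor of $g_Y$ is Einstein with constant $-1$, so
$$\RR(u_\infty-1,u_\infty-1)=\sum_j(c_j-1)^2\dim\p_j^-=|u_\infty-1|^2.$$
It follows that $\RR(u-1,u-1)-|u-1|^2\to0$ uniformly.

As $u$ stays in a compact set, we have $\varphi-m\leq C|u-1|^2$. As $\hat\nabla$ preserves $\p^-$, we have $|\II|^2\leq|\Upsilon|^2=W/\tau$. By Lemma \ref{phi lemma} and Proposition \ref{decay},
$$\LL(\varphi-m)\leq\frac{o(1)-c(\varphi-m)}{\tau}.$$
Since $\int^\infty dt/\tau=\infty$, the maximum principle shows that $\varphi\to m$ uniformly. This means that $u\to1$.
\end{proof}

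We now restrict to $\Omega_X=(\bar\q\cap\k^\C)\oplus\p^-$ and dualise. In invariant frames, for $V\in\q\cap\k^\C$ and $V'\in\p^+$, we obtain
\begin{equation}\label{blocks}
\begin{gathered}
g_t(V,\bar V)\leq C|V|_1^2,\qquad |g_t(V,\bar V')|\leq o(t^{1/2})\,|V|_1|V'|_1,\\
g_t(V',\bar V')=(1+o(1))\,t\,g_Y(V',\bar V').
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Long-time existence is Corollary \ref{regularity}, and \eqref{blocks} shows that $\omega_t/t\to\pi^*\omega_Y$ uniformly.

Since $u\to1$, we have $g_t/t\geq(1-o(1))\pi^*g_Y$. Conversely, we can lift a minimising geodesic of $Y$ to a curve on which $\vartheta_\k$ vanishes. By \eqref{blocks}, the $(g_t/t)$-length of the lift exceeds the length of the geodesic by $o(1)$. The fibres of $\pi$ have $(g_t/t)$-diameter $O(t^{-1/2})$. So $\pi$ distorts distances by $o(1)$, which proves Gromov--Hausdorff convergence.

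Finally, we return to the original lattice. The solution on the finite cover is invariant under the deck group, by uniqueness, and $\pi$ is equivariant. Hence all the conclusions descend.
\end{proof}

\begin{proof}[Proof of Theorem \ref{refined}]
It suffices to work on the finite cover. We first compare $g_t^\circ$ with $\Xi^*g_t^\circ$, which is the metric given by the same formula in invariant frames. The forms $\gamma^a$ vanish on the fibres of $N\to Y$, because these are flag manifolds. So the difference $\Xi^*g^\circ_t-g^\circ_t$ is a fixed tensor, each of whose terms contains a factor annihilating the fibres of $\pi$. Its $C^k(X,g^\circ_t)$-norm is therefore $O(t^{-1/2})$, and we may replace $g^\circ_t$ by $\Xi^*g^\circ_t$.

Part (a) is now Proposition \ref{C0}. The bound on the Riemannian curvature in (b) follows from Corollary \ref{regularity}. By that corollary and interpolation, $\Upsilon\to0$ implies $\bar\nabla\Upsilon\to0$. Since $|\hat F|\leq C/\tau$, the Chern curvature of $H$ tends to zero. So does the Bismut curvature, by Proposition \ref{HYM} (iii).

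Let us prove (c). Here $\k=\k_n$, so every limit metric $H_\infty$ is $\ad\k$-invariant. Let $\z$ be the centre of $\k$. By Schur's lemma, $\z^\C$ and the simple ideals of $\k^\C$ are mutually $H_\infty$-orthogonal, and on each simple ideal $H_\infty$ is a multiple of $b(\cdot,\bar\cdot)$. Compatibility forces this multiple to be $1$. On $\z^\C$ we have $\nabla^K=d$, so $H_\infty$ is constant there. Thus $H_\infty|_{\k^\C}$ is constant in invariant frames and $T$-invariant.

Along the corresponding sequence of times, $g_t|_{\q\cap\k^\C}$ converges to the dual of $H_\infty|_{\bar\q\cap\k^\C}$. For this limit, $\l$ and the compact root spaces are mutually orthogonal. It agrees with $b$ on the root spaces, and it is a constant Hermitian form $h_\infty$ on $\l$.

To identify $h_\infty$, let $Z\in\l$. The bundle $T^{1,0}X$ is smoothly trivial, so $\rho_B=d\psi$ for some $1$-form $\psi$. The fields $Z$ and $\bar Z$ commute and preserve $\nu$. Hence
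$$\frac{d}{dt}\int_X\omega_t(Z,\bar Z)\,d\nu=-\int_X\big(Z\psi(\bar Z)-\bar Z\psi(Z)\big)\,d\nu=0.$$
By Proposition \ref{kwong} (iii), $h_\infty(Z,Z)=b(Z,\bar Z)$. So all subsequential limits agree with $b$ on $\q\cap\k^\C$. Together with \eqref{blocks}, this proves (c) for $k=0$. The case $k\geq1$ follows by interpolation from Corollary \ref{regularity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{type}]
Again we work on the finite cover, so that $Y$ is an aspherical manifold. Suppose that $t\max_X|\mathrm{Rm}(g_t)|$ stays bounded along a sequence of times tending to infinity. Along this sequence, $(X,g_t/t)$ converges to $Y$ with bounded sectional curvature. By Fukaya's fibration theorem \cite{Fuk}, $X$ is then a fibre bundle over $Y$ whose fibre is an infranilmanifold. So $X$ is aspherical. However, $\pi_3(X)=\pi_3(K)$, and this group is non-zero unless $\k$ is abelian. Finally, $\k$ is abelian only when $\g$ is a sum of copies of $\sl(2,\R)$.
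\end{proof}

\begin{remark}
When $\g$ has compact ideals, Theorem \ref{refined} shows that the Bismut curvature tends to zero, but we have not identified the limiting metric on the fibres. It cannot always be $b|_\k$. Indeed, if $G$ and $\Gamma$ are products with a compact factor $G_c$, then the complexification of $G_c$ acts holomorphically on $X$, and it moves this metric.
\end{remark}

\end{document}
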